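\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defini}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\CM}{\mathbb C}
\newcommand{\RM}{\mathbb R}
\newcommand{\ZM}{\mathbb Z}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Vv}{\mathcal V}
\newcommand{\BG}{\mathfrak B}
\newcommand{\Cr}{C^\ast_{red}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Spectral continuity beyond amenability]{Spectral continuity beyond amenability:\\ exact groupoids and optimal rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For which aperiodic systems does the convergence of the underlying structures force the convergence of the spectra? And at what speed? Beckus, Bellissard and De Nittis proved that, over an amenable groupoid, the spectrum is a continuous function of the closed invariant subset. Here the range of validity of their theorem is determined. For a second countable locally compact Hausdorff groupoid with a Haar system, spectral continuity holds in all fibrewise compact extensions, with arbitrary cocycles, if and only if the groupoid is amenable at infinity. A single extension, the Bernoulli groupoid, detects any failure. The proof also shows that Kirchberg--Wassermann exactness, amenability at infinity and strong amenability at infinity coincide, which answers a question of Anantharaman-Delaroche. For subshifts over a finitely generated group, the optimal rate of convergence is identified with the property~A profile of the group.
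\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\noindent Let $\Gamma$ be a groupoid with unit space $X$, let $\sigma$ be a $2$-cocycle, and let $\Jj(\Gamma)$ be the space of closed invariant subsets of $X$. Throughout, groupoids are second countable, locally compact, Hausdorff and endowed with a Haar system $(\mu^x)_{x\in X}$. Any $f\in\Cr(\Gamma,\sigma)$ has a restriction $f_M$ to each $M\in\Jj(\Gamma)$. The pair $(\Gamma,\sigma)$ will be called {\em spectrally continuous} if
$$M\in\Jj(\Gamma)\;\longmapsto\;\spec(f_M)$$
is continuous for the Hausdorff metric $d_H$, for every normal $f$. The main theorem of Beckus, Bellissard and De Nittis \cite[Theorem 3]{BBD} asserts that this is so when $\Gamma$ is amenable and $X$ is compact.

The present paper replaces this sufficient condition by necessary and sufficient ones. Theorem~\ref{th-crit} does so for one groupoid with one cocycle. The main result, Theorem~\ref{th-main}, does so for all the systems built over a given groupoid, and there the condition is geometric. Neither theorem requires $\Gamma$ to be \'etale or $X$ to be compact. Theorem~\ref{th-rate} gives the optimal rate for subshifts. Standard definitions are recalled in Section~\ref{sect-remind}.

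\subsection{Localizing the Norm: a Strategy}

In \cite{BBD}, upper semi-continuity of the norm comes from the full $C^\ast$-algebra, and this is why amenability is needed. Here only the regular representations $\pi_x$ on $L^2(\Gamma^x,\mu^x)$ are used. For a compact set $L\subseteq\Gamma$, a subset of $\Gamma^x$ is called {\em $L$-small} if it lies in $\alpha L$ for some $\alpha\in\Gamma^x$.

\begin{defini}\label{def-loc}
A function $f\in C_c(\Gamma)$ is localizable if for each $\theta>0$ there is a compact $L\subseteq\Gamma$ with the following property. For every $x\in X$ there is $\psi\in L^2(\Gamma^x,\mu^x)$, vanishing off an $L$-small set, such that
$$\|\psi\|\le1\,,\qquad \|\pi_x(f)\psi\|\ge\|\pi_x(f)\|-\theta\,.$$
\end{defini}

\begin{theo}\label{th-crit}
The pair $(\Gamma,\sigma)$ is spectrally continuous if and only if every $f\in C_c(\Gamma)$ is localizable.
\end{theo}

\noindent Slowly varying partitions of unity on the fibers localize norms, by a familiar commutator estimate. The work lies in the converse. Given a weight on a fiber, an operator is built which has this weight as its ground state. Localizing its norm yields one test function of small weighted energy. A convexity argument then assembles such test functions into a partition of unity.

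\subsection{The Case of Dynamical Systems}

Let a countable group $G$ act on a compact metrizable space $Z$. A generalized Schr\"odinger operator is a family of self-adjoint operators
\begin{equation}\label{eq-H}
(H_z\psi)(g)=\sum_{h\in G}t_h(g^{-1}z)\,\psi(gh)\,,\qquad z\in Z\,,\;\psi\in\ell^2(G)\,,
\end{equation}
where the $t_h$ are continuous and only finitely many are nonzero. For a closed invariant $Y\subseteq Z$, the set $\spec(H_Y)$ is the closure of $\bigcup_{z\in Y}\spec(H_z)$. The group is {\em exact} if it acts amenably on some compact space. Amenable, hyperbolic and linear groups are exact \cite{BO}.

\begin{theo}\label{th-dyn}
(a) If $G$ is exact, then $Y\mapsto\spec(H_Y)$ is continuous for every $Z$ and every generalized Schr\"odinger operator.

(b) Let $G$ be generated by a finite symmetric set $S\not\ni e$. If $G$ is not exact, there is a finite set $\Vv\subset\RM$ such that, for
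$$(H_V\psi)(g)=-\sum_{s\in S}\psi(gs)+V(g)\psi(g)\,,\qquad V\in\Vv^G\,,$$
the map $Y\mapsto\inf\spec(H_Y)$ is discontinuous on the subshifts of $\Vv^G$.
\end{theo}

\subsection{The Case of Groupoids}

The role of $Z$ is now played by an {\em extension} of $\Gamma$. This means a second countable locally compact Hausdorff $\Gamma$-space $Z$ whose anchor map $p:Z\to X$ is proper and onto. In physical terms, $\Gamma$ describes the positions of the atoms and $Z$ adds a decoration, such as a potential. The choice $Z=X$ gives $Z\rtimes\Gamma=\Gamma$.

Following \cite{AD}, $\Gamma$ is {\em amenable at infinity} if $Z\rtimes\Gamma$ is amenable for some extension $Z$. It is {\em strongly} amenable at infinity if, in addition, $p$ can be required to have a continuous section. The {\em Bernoulli groupoid} of $\Gamma$ is $\BG\rtimes\Gamma$, where the extension $\BG$ is the analog of the full shift $[0,1]^G$ (Section~\ref{ssect-bern}). Uniform property~A is a condition on the large scale geometry of the fibers (Definition~\ref{def-A}).

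\begin{theo}\label{th-main}
For a groupoid $\Gamma$, the following are equivalent.
\begin{itemize}
\item[(i)] For every extension $Z$ and every $2$-cocycle $\sigma$ on $Z\rtimes\Gamma$, the pair $(Z\rtimes\Gamma,\sigma)$ is spectrally continuous.
\item[(ii)] The Bernoulli groupoid of $\Gamma$, with trivial cocycle, is spectrally continuous.
\item[(iii)] $\Gamma$ has uniform property A.
\item[(iv)] $\Gamma$ is strongly amenable at infinity.
\item[(v)] $\Gamma$ is amenable at infinity.
\item[(vi)] $\Gamma$ is exact in the sense of Kirchberg and Wassermann.
\item[(vii)] The Bernoulli groupoid of $\Gamma$ is inner exact.
\end{itemize}
\end{theo}

\noindent Theorem~\ref{th-dyn}(a) is the implication (v)$\Rightarrow$(i) for $\Gamma=G$.

\begin{rem}
Amenability passes to extensions. Hence the theorem of \cite{BBD} says precisely that an amenable $\Gamma$ with compact unit space satisfies (i), and Theorem~\ref{th-main} gives the weakest hypothesis for that conclusion. Extensions cannot be left out of the converse: a group has only one unit, so it is spectrally continuous for trivial reasons. \qed
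\end{rem}

\begin{rem}
Whether (vi) is equivalent to (iv) or (v) for locally compact groupoids is the first of the open questions listed in the introduction of \cite{AD}. The equivalence of (iv) and (v) is also left open there, even for \'etale groupoids. \qed
\end{rem}

\begin{coro}\label{cor-proper}
Let $c:\Gamma\to G$ be a proper continuous homomorphism into an exact second countable locally compact group. Then $(\Gamma,\sigma)$ is spectrally continuous for every $\sigma$.
\end{coro}

\begin{proof}
The group $G$ has uniform property A. If $\phi$ vanishes off an $L$-small subset of $G$, then on each fiber of $\Gamma$ the function $\phi\circ c$ vanishes off a $c^{-1}(L^{-1}L)$-small set. So the partitions in Definition~\ref{def-A} pull back to $\Gamma$.
\end{proof}

\noindent This covers, for instance, the transversal groupoid of any Delone set in $SL_2(\RM)$, twisted by a magnetic field.

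\subsection{How Fast Do the Spectra Converge?}\label{ssect-rate}

Let $G$ be infinite and generated by a finite symmetric set $S\not\ni e$ with $D$ elements. The word length is $|\cdot|$, the closed balls are $B(c,n)$, and $B(n)=B(e,n)$. The {\em property A profile} $\eps_G(n)$ (compare \cite{Te}) is the infimum of the numbers $\eps$ for which there is a countable family of functions $\phi_i\ge0$ on $G$, each supported in a ball of radius $n$, with
$$\sum_i\phi_i(g)^2=1\,,\qquad\sum_i|\phi_i(gs)-\phi_i(g)|^2\le\eps^2\,,\qquad g\in G\,,\;s\in S\,.$$
Replacing all the functions attached to one center $c$ by their $\ell^2$-sum $\phi_c$, such a family can be indexed by $G$. The profile is non-increasing, and $\sqrt2/(2n+1)\le\eps_G(n)\le\sqrt2$.

Let $\Aa$ be a finite alphabet. A {\em Hamiltonian of range $R$} is a self-adjoint family \eqref{eq-H} on $\ell^2(G,\CM^m)$, with $Z=\Aa^G$, such that the matrices $t_h(z)$ depend only on $z|_{B(R)}$ and vanish for $|h|>R$. Let $|H|=\sum_h|h|\max_z\|t_h(z)\|$. Two subshifts are {\em $n$-close} if they have the same set of patterns on $B(n)$.

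\begin{theo}\label{th-rate}
(a) If $H$ has range $R$ and if $Y,Y'$ are $(n+2R)$-close, then
$$d_H\big(\spec(H_Y),\spec(H_{Y'})\big)\le|H|\,\eps_G(n)\,.$$

(b) For every $n$ there are a Hamiltonian of range $1$ over six letters, with $|H|>0$, and $n$-close subshifts $Y,Y'$ such that
$$d_H\big(\spec(H_Y),\spec(H_{Y'})\big)\ge\frac{|H|\,\eps_G(n)}{50D^2}\,.$$
\end{theo}

\noindent For $\tau>0$, say that $G$ has {\em $\tau$-H\"older spectra} if for each $R$ there is $C_R$ such that the distance above is at most $C_R|H|n^{-\tau}$, for all $H$ of range $R$, all $n>2R$ and all $n$-close subshifts. The case $\tau=1$ is called {\em Lipschitz}.

\begin{coro}\label{cor-holder}
The group $G$ has $\tau$-H\"older spectra if and only if $\eps_G(n)=O(n^{-\tau})$. Groups of finite Assouad--Nagata dimension, in particular hyperbolic groups and polycyclic groups, have Lipschitz spectra. There is a finitely generated amenable group which does not have $\tau$-H\"older spectra for any $\tau>0$.
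\end{coro}

\subsection{Earlier Work: a Review}

\subsubsection{Continuous Fields}
The proof in \cite{BBD} builds on Rieffel \cite{Ri} and on Landsman and Ramazan \cite{LR}. Beyond amenability, Stoiber \cite{St} obtained continuity for fields of \'etale groupoids with rapid decay (see Remark~\ref{rem-RD}). He also noted that the equality of the full and reduced algebras of $\Gamma$ alone is not sufficient.

\subsubsection{Exactness}
The closest ancestor of Theorem~\ref{th-main} is due to Kirchberg and Wassermann \cite{KW}: a group is exact if and only if its reduced crossed products preserve the continuity of bundles of arbitrary $C^\ast$-algebras. The equivalence of (v) and (vi) is known for locally compact groups \cite{BCL,OS}. The equivalence of (iv), (v) and (vi) is known for inner amenable \'etale groupoids \cite{AD}. For trivial cocycles, (v)$\Rightarrow$(i), and hence Theorem~\ref{th-dyn}(a), can be deduced from known exactness results by Rieffel's argument. The main new implications are (ii)$\Rightarrow$(iii) and (iii)$\Rightarrow$(iv).

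\subsubsection{Coarse Geometry}
Definition~\ref{def-loc} adapts the operator norm localization of \cite{CTWY}, and Definition~\ref{def-A} adapts Yu's property~A \cite{Yu}. Sako \cite{Sa} proved that these two properties agree for discrete metric spaces of bounded geometry. Extracting F{\o}lner functions from a localized Laplacian is an idea of \cite{BNSWW}, used also in \cite{RW,BCL}. Passing from weighted F{\o}lner conditions to property~A by convex duality is also a known idea; see \cite{El}. The commutator argument of Proposition~\ref{prop-IMS} and Theorem~\ref{th-rate}(a) is the classical IMS localization; see \cite{SW} for a related use of property~A.

\subsubsection{Rates}
Lipschitz estimates were proved for lattices in $\RM^d$ in \cite{BBC}, and for groups of strict polynomial growth in \cite{BT}. The thesis \cite{Be} treats the lamplighter group by the method of \cite{BT}, and reviews optimality for $G=\ZM$. Related local estimates in doubling spaces are given in \cite{Wi}. All these works concern amenable geometries.

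\section{Groupoids: a Reminder}\label{sect-remind}

\subsection{Definitions}

The range and source maps $r,s$ are open, because a Haar system exists. Hence the closure of an invariant set is invariant. The fibers are $\Gamma^x=r^{-1}(x)$, and $\Gamma\times_r\Gamma$ is the set of pairs with the same range. Integration over a fiber with respect to $\mu^x$ is written $d\gamma$, $d\eta$, $d\zeta$. Cocycles are continuous, normalized and circle-valued.

A nonempty compact set $K\subseteq\Gamma$ is {\em admissible} if $K=K^{-1}$ and $r(K)\subseteq K$. Every compact set lies in the interior of an admissible one. A {\em $K$-pair} is a pair $(\gamma,\eta)\in\Gamma\times_r\Gamma$ with $\gamma^{-1}\eta\in K$. For admissible $K$ this forces $s(\gamma),s(\eta)\in K$.

The space $\Jj(\Gamma)$ contains the empty set and carries the Chabauty--Fell topology. This topology is generated by the conditions ``$M$ meets a given open set'' and ``$M$ misses a given compact set''. The closed subsets of $X$ form a compact space, in which $\Jj(\Gamma)$ is closed since $r$ is open. If $X$ is compact, then $\emptyset$ is isolated and is discarded, and the Hausdorff topology of \cite{BBD} is recovered.

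For an extension $Z$, the groupoid $Z\rtimes\Gamma$ consists of the pairs $(z,\gamma)$ with $p(z)=r(\gamma)$. Such a pair has range $z$ and source $\gamma^{-1}z$. The projection onto $\Gamma$ is proper. It identifies the fiber over $z$, with its Haar measure, with $(\Gamma^{p(z)},\mu^{p(z)})$.

The continuity of all the integrals below comes from the vague continuity of $x\mapsto(\mu^x)^{\otimes k}$ and from the following observation.

\begin{itemize}
\item[(C)] Let $t_n\to t$ in a locally compact metrizable space $T$, and let $\nu_n\to\nu$ vaguely, as positive Radon measures on $\Gamma^k$. Let $\Phi$ be continuous on a closed subset of $T\times\Gamma^k$ containing all $\{t_n\}\times\supp\nu_n$ and $\{t\}\times\supp\nu$. If the support of $\Phi$ is compact over compact subsets of $T$, then $\int\Phi(t_n,\cdot)\,d\nu_n\to\int\Phi(t,\cdot)\,d\nu$.
\end{itemize}

\noindent Indeed, by a cutoff and Tietze's theorem it may be assumed that $\Phi\in C_c(T\times\Gamma^k)$. Then $\Phi(t_n,\cdot)\to\Phi(t,\cdot)$ uniformly, with supports in a fixed compact set.

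\subsection{The Reduced $C^\ast$-algebra}

For $f\in C_c(\Gamma)$ let
$$(\pi_x(f)\psi)(\gamma)=\int_{\Gamma^x}f(\gamma^{-1}\eta)\,\sigma(\gamma,\gamma^{-1}\eta)\,\psi(\eta)\,d\eta\,.$$
By the Schur test, $\|\pi_x(f)\|$ is at most
$$\|f\|_I=\sup_y\max\Big\{\int_{\Gamma^y}|f(\gamma)|\,d\gamma\,,\int_{\Gamma^y}|f(\gamma^{-1})|\,d\gamma\Big\}\,.$$
The algebra $\Cr(\Gamma,\sigma)$ is the completion of the twisted convolution algebra for the norm $\sup_x\|\pi_x(f)\|$. Restriction to $\Gamma_M=r^{-1}(M)$ is a $\ast$-homomorphism, and $\|f_M\|=\sup_{x\in M}\|\pi_x(f)\|$, with $\|f_\emptyset\|=0$. As in \cite{BBD}, if $\Cr(\Gamma,\sigma)$ has no unit, then $0$ is included in every $\spec(f_M)$.

For $\alpha\in\Gamma$, {\em translation by $\alpha$} is the unitary sending $\psi\in L^2(\Gamma^{s(\alpha)})$ to the function $\alpha\gamma\mapsto\overline{\sigma(\alpha,\gamma)}\,\psi(\gamma)$. It intertwines $\pi_{s(\alpha)}$ with $\pi_{r(\alpha)}$.

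\subsection{Amenability, Exactness and Property A}

The groupoid $\Gamma$ is {\em amenable} \cite{AR} if there are functions $g_n\ge0$ in $C_c(\Gamma)$, with $\mu^x(g_n)\le1$, such that
$$\mu^x(g_n)\to1\,,\qquad\int_{\Gamma^{r(\gamma)}}|g_n(\gamma^{-1}\eta)-g_n(\eta)|\,d\eta\to0\,,$$
uniformly for $x$ and $\gamma$ in compact sets. It is {\em exact} in the sense of Kirchberg and Wassermann if the reduced crossed product by $\Gamma$ preserves equivariant short exact sequences. It is {\em inner exact} if, for every $M\in\Jj(\Gamma)$, the kernel of $f\mapsto f_M$ on $\Cr(\Gamma)$ is the closure of $C_c(\Gamma\setminus\Gamma_M)$. Two facts are quoted from \cite{AD}. They serve only for the conditions (vi) and (vii).
\begin{itemize}
\item[(E1)] A groupoid which is amenable at infinity is exact.
\item[(E2)] For a locally compact $\Gamma$-space $Y$, the reduced crossed product of $C_0(Y)$ by $\Gamma$ is canonically $\Cr(Y\rtimes\Gamma)$.
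\end{itemize}

\begin{defini}\label{def-A}
A $(K,\eps,L)$-partition of a compact set $C\subseteq\Gamma^x$ is a finite family of Borel functions $\phi_i:C\to[0,1]$, each vanishing off an $L$-small set, such that $\sum_i\phi_i^2=1$ and
$$\sum_i|\phi_i(\gamma)-\phi_i(\eta)|^2\le\eps^2\qquad\text{for all $K$-pairs $(\gamma,\eta)$ in $C$}\,.$$
The groupoid $\Gamma$ has uniform property A if, for each admissible $K$ and each $\eps>0$, there is a compact $L$ such that, for all $x\in X$, every compact $C\subseteq\Gamma^x$ with $s(C)\subseteq K$ has a $(K,\eps,L)$-partition.
\end{defini}

\noindent No regularity in $x$ is required. The $\phi_i$ are extended by zero outside $C$.

\section{Localization of the Norm}

\subsection{Proof of Theorem~\ref{th-crit}}

(i) {\em Spectral continuity holds if and only if $M\mapsto\|f_M\|$ is continuous for all $f\in C_c(\Gamma)$.} One direction follows by considering $f^\ast f$. Conversely, the continuity of the norm extends by density to all of $\Cr(\Gamma,\sigma)$. Let $f$ be normal, let $O\subseteq\CM$ be open and let $F\subseteq\CM$ be closed. Choose continuous $\phi,\chi:\CM\to[0,1]$ with $\{\phi>0\}=O$ and $\{\chi=1\}=F$. Then $\spec(f_M)$ meets $O$ exactly when $\|\phi(f)_M\|>0$, and it misses $F$ exactly when $\|\chi(f)_M\|<1$. Both conditions are open in $M$. In the non-unital case, there is nothing to prove for a set $O$ or $F$ containing $0$, and otherwise $\phi,\chi$ can be taken to vanish at $0$.

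(ii) {\em For $f,h\in C_c(\Gamma)$, with $h$ acting by multiplication, $x\mapsto\|\pi_x(f)h\|$ belongs to $C_c(X)$.} The kernels of the operators $A_x=\pi_x(f)h$ are the restrictions of one function in $C_c(\Gamma\times_r\Gamma)$. So $A_x=0$ off a compact set, and the Hilbert--Schmidt norms are bounded by some $B$. By (C), $x\mapsto\operatorname{Tr}(A_x^\ast A_x)^k$ is continuous. The inequalities
$$\|A_x\|\le\big(\operatorname{Tr}(A_x^\ast A_x)^k\big)^{1/2k}\le\|A_x\|^{1-1/k}B^{1/k}$$
exhibit $\|A_x\|$ as a uniform limit of continuous functions.

(iii) Choose $h_n\in C_c(\Gamma)$ with $0\le h_n\le h_{n+1}\le1$, eventually equal to $1$ on each compact set. By (ii), the functions
$$N_n(M)=\sup_{x\in M}\|\pi_x(f)h_n\|$$
are continuous on the compact space $\Jj(\Gamma)$. They increase to $\|f_M\|$. By Dini's theorem, $M\mapsto\|f_M\|$ is continuous if and only if the convergence is uniform.

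(iv) Let $f$ be localizable, let $\theta,L$ be as in Definition~\ref{def-loc}, and let $x\in M$. Translation by $\alpha^{-1}$ takes a vector supported in $\alpha L\subseteq\Gamma^x$ to a vector supported in $L\cap\Gamma^{s(\alpha)}$, and $s(\alpha)\in M$. Hence $N_n(M)\ge\|f_M\|-\theta$ for all $M$, as soon as $h_n=1$ on $L$.

Conversely, assume that $N_n(M)>\|f_M\|-\theta$ for all $M$. Take for $M$ the closure of the orbit of $x$. By (ii), there are $y$ in this orbit and a unit vector $\psi$ with $\|\pi_y(f)h_n\psi\|>\|\pi_x(f)\|-\theta$. Translating $h_n\psi$ to $\Gamma^x$ shows that $L=\supp h_n$ fulfills Definition~\ref{def-loc}. \qed

\subsection{Sufficient Conditions}

The first one is Rieffel's argument \cite{Ri}.

\begin{lemma}\label{lem-inner}
An inner exact groupoid, with trivial cocycle, is spectrally continuous.
\end{lemma}

\begin{proof}
The map $M\mapsto\|f_M\|=\sup_nN_n(M)$ is always lower semi-continuous. Given $M$ and $\theta>0$, inner exactness provides $g\in C_c(\Gamma\setminus\Gamma_M)$ with $\|f-g\|\le\|f_M\|+\theta$. The sets $M'$ missing $r(\supp g)$ form a neighborhood of $M$. For them $g_{M'}=0$, so that $\|f_{M'}\|\le\|f_M\|+\theta$.
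\end{proof}

\begin{rem}\label{rem-RD}
The groupoids of \cite{St} also satisfy the conditions of Theorem~\ref{th-crit}. They are \'etale, and $\|g\|\le C\|(1+l)^qg\|_2$ for self-adjoint $g\in C_c(\Gamma)$, where $l$ is a continuous length function and $\|g\|_2=\sup_x\|g\|_{\ell^2(\Gamma^x)}$. This inequality persists on each $\Gamma_M$, as is seen by multiplying $g$ on both sides by a function $X\to[0,1]$ equal to $1$ on $M$ and supported near $M$. For $g=(f^\ast f)^n$ it gives $\|g_M\|_2\le\|f_M\|^{2n}\le C_fn^q\|g_M\|_2$. So $\|f_M\|$ is the uniform limit of the continuous functions $\|g_M\|_2^{1/2n}$. \qed
\end{rem}

\begin{proposi}\label{prop-IMS}
If $\Gamma$ has uniform property A, then $(Z\rtimes\Gamma,\sigma)$ is spectrally continuous for every extension $Z$ and every cocycle $\sigma$.
\end{proposi}

\begin{proof}
The projection $Z\rtimes\Gamma\to\Gamma$ is proper and identifies the fibers, so $Z\rtimes\Gamma$ inherits uniform property~A. By Theorem~\ref{th-crit} it therefore suffices to localize $f\in C_c(\Gamma)$, for an arbitrary cocycle on $\Gamma$.

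Given $\theta$, choose an admissible $K\supseteq\supp f$ and $\eps>0$ with $\eps\|f\|_I\le\theta/2$. Let $L$ be given by Definition~\ref{def-A}, and put $A=\pi_x(f)$. If $\|A\|\le\theta$, the zero vector works. Otherwise there is a unit vector $\psi$, supported in a compact set $C_0\subseteq\Gamma^x\cap s^{-1}(K)$, with $\|A\psi\|\ge\|A\|-\theta/2$. The set $C=C_0K$ contains $C_0$, and $s(C)\subseteq K$. Moreover $A$ maps $L^2(C_0)$ into $L^2(C)$. For a $(K,\eps,L)$-partition $(\phi_i)$ of $C$, Minkowski's inequality gives
$$\Big(\sum_i\big|([A,\phi_i]\psi)(\gamma)\big|^2\Big)^{1/2}\le\eps\int|f(\gamma^{-1}\eta)|\,|\psi(\eta)|\,d\eta\,.$$
The right-hand side has $L^2$-norm at most $\eps\|f\|_I$. Consequently
$$\Big(\sum_i\|A\phi_i\psi\|^2\Big)^{1/2}\ge\Big(\sum_i\|\phi_iA\psi\|^2\Big)^{1/2}-\frac\theta2\ge\|A\|-\theta\,.$$
Since $\sum_i\|\phi_i\psi\|^2=1$, some nonzero $\phi_i\psi$ satisfies $\|A\phi_i\psi\|\ge(\|A\|-\theta)\|\phi_i\psi\|$.
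\end{proof}

\section{The Bernoulli Groupoid}

\subsection{The Bernoulli Groupoid: Definition}\label{ssect-bern}

For $k\ge1$, let $\BG_k$ be the set of pairs $(x,w)$ with $x\in X$, $w\in L^\infty((\Gamma^x)^k)$ and $0\le w\le1$. It is topologized by the convergence of $x$ together with the vague convergence of the measure $w\,(\mu^x)^{\otimes k}$ on $\Gamma^k$. An arrow $\gamma$ acts by
$$\gamma\,(s(\gamma),w)=\big(r(\gamma),\,w(\gamma^{-1}\cdot,\dots,\gamma^{-1}\cdot)\big)\,.$$

\begin{lemma}\label{lem-B}
Each $\BG_k$ is an extension of $\Gamma$.
\end{lemma}

\begin{proof}
The positive Radon measures on $\Gamma^k$ form a separable metrizable space for the vague topology. By the Radon--Nikodym theorem, $\BG_k$ is the set of pairs $(x,\nu)$ with $\nu\le(\mu^x)^{\otimes k}$. This set is closed. Over a compact subset of $X$ it is vaguely bounded, hence compact. So $\BG_k$ is locally compact and $p(x,w)=x$ is proper and onto. The action is continuous by (C).
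\end{proof}

\noindent The {\em Bernoulli groupoid} is $\BG\rtimes\Gamma$ with $\BG=\BG_1$. For $f\in C_c(\Gamma)$ let
$$\widehat f\big((x,w),\gamma\big)=\int_{\Gamma^x}f(\zeta)\,w(\zeta)\,f(\zeta^{-1}\gamma)\,d\zeta\,.$$
This function is continuous by (C), and it vanishes unless $\gamma\in(\supp f)^2$. So $\widehat f\in C_c(\BG\rtimes\Gamma)$. For the trivial cocycle, left invariance gives
\begin{equation}\label{eq-FwF}
\pi_{(x,w)}(\widehat f\,)=\pi_x(f)\,w\,\pi_x(f)\,.
\end{equation}

\subsection{Tempered Weights on Graphs}

Let $N$ be a countable graph with degrees at most $D$, where $D\ge1$. Adjacency is written $a\sim b$, and $|\nabla\phi|^2(a)=\sum_{b\sim a}|\phi(a)-\phi(b)|^2$. A weight $\rho:N\to[0,\infty)$ is called {\em tempered} if it is nonzero, summable, and $\rho(a)\le4D\rho(b)$ whenever $a\sim b$.

\begin{lemma}\label{lem-graph}
Let $\Ss$ be a family of finite subsets of $N$ and let $0<\delta\le1/3$. Assume that for every tempered $\rho$ there is a real function $\phi$, supported in a member of $\Ss$, with
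\begin{equation}\label{eq-folner}
\sum_a\rho(a)\,|\nabla\phi|^2(a)<\delta^2\sum_a\rho(a)\,\phi(a)^2\,.
\end{equation}
Then every finite $F\subseteq N$ carries finitely many functions $\phi_i:F\to[0,1]$, each supported in a member of $\Ss$, such that $\sum_i\phi_i^2=1$ and
$$\sum_i|\phi_i(a)-\phi_i(b)|^2\le(4\delta)^2\,,\qquad a,b\in F\,,\;a\sim b\,.$$
\end{lemma}

\begin{proof}
(i) For $c\in F$ let $\rho_c(a)=(4D)^{-\dist(c,a)}$, which is zero off the component of $c$. Any nonzero combination of the $\rho_c$ with nonnegative coefficients is tempered. To each real $\phi$ supported in a member of $\Ss$ attach the vector
$$\Big(\sum_a\rho_c(a)\big(\delta^2\phi(a)^2-|\nabla\phi|^2(a)\big)\Big)_{c\in F}\in\RM^F\,.$$
The finite sums of such vectors form a convex cone. If it missed the open positive orthant, some nonzero $\nu\in[0,\infty)^F$ would pair nonpositively with it. This contradicts \eqref{eq-folner} for $\rho=\sum_c\nu_c\rho_c$. Hence there is $\Phi:N\to\RM^m$, with each coordinate supported in a member of $\Ss$, such that
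$$E_c<\delta^2S_c\quad\text{for all }c\in F\,,\qquad E_c=\sum_a\rho_c(a)|\nabla\Phi|^2(a)\,,\quad S_c=\sum_a\rho_c(a)|\Phi(a)|^2\,.$$

(ii) Fix $c\in F$. For each $a\ne c$ in its component, choose a neighbor $a'$ closer to $c$. Then $\rho_c(a)=\rho_c(a')/(4D)$ and $|\Phi(a)|^2\le2|\Phi(a')|^2+2|\nabla\Phi|^2(a)$. A vertex occurs as $a'$ at most $D$ times. Summing over $a$ gives
$$S_c\le|\Phi(c)|^2+\tfrac12S_c+2E_c\le|\Phi(c)|^2+\tfrac34S_c\,.$$
Thus $0<S_c\le4|\Phi(c)|^2$ and $|\nabla\Phi|^2(c)\le E_c\le4\delta^2|\Phi(c)|^2$. For adjacent $b,c\in F$ it follows that
$$\left|\frac{\Phi(c)}{|\Phi(c)|}-\frac{\Phi(b)}{|\Phi(b)|}\right|\le\frac{2\,|\Phi(c)-\Phi(b)|}{|\Phi(c)|}\le4\delta\,.$$
The functions $\phi_i=|\Phi_i|/|\Phi|$ have the required properties.
\end{proof}

\subsection{From Spectral Continuity to Property A}

\begin{proposi}\label{prop-conv}
If the Bernoulli groupoid of $\Gamma$ is spectrally continuous for the trivial cocycle, then $\Gamma$ has uniform property A.
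\end{proposi}

\begin{proof}
(i) {\em Constants.} Let $K$ be admissible and let $\eps>0$. Choose an admissible $U$ containing $K$ in its interior. The continuity and the full support of the Haar system give
$$v_0=\inf_{y\in K\cap X}\mu^y(U)>0\,,\qquad v_1=\sup_{y\in X}\mu^y(U^6)<\infty\,.$$
Let $D\ge v_1/v_0$ be an integer and let $\delta=\min\{\eps/4,1/3\}$. Choose $f\in C_c(\Gamma)$ with $f(\gamma^{-1})=f(\gamma)\ge0$ and $f\ge1/v_0$ on $U^8$. Choose $0<\theta\le1/2$ with
\begin{equation}\label{eq-theta}
8\sqrt D\,(v_1/v_0)\,\|f\|_I^2\,\theta<\delta^2\,.
\end{equation}
By Theorem~\ref{th-crit}, $\widehat f$ is localizable. Let $L_0$ be the projection to $\Gamma$ of the compact set attached to $\theta$, and put $L_1=L_0(\supp f)U^2$. None of these data depends on a choice of unit.

(ii) {\em Discretization.} Fix $x\in X$ and put $\Omega=\Gamma^x\cap s^{-1}(K)$. Let $N\subseteq\Omega$ be maximal such that the sets $aU$, $a\in N$, are pairwise disjoint. Each of them has measure at least $v_0$, so $N$ meets every compact set in a finite set. By maximality the sets $aU^2$ cover $\Omega$. Hence $\Omega$ is covered by pairwise disjoint Borel sets $Q_a$ with $aU\subseteq Q_a\subseteq aU^2$. Their measures lie in $[v_0,v_1]$.

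For distinct $a,b\in N$ let $a\sim b$ mean that $a^{-1}b\in U^5$. In that case $bU\subseteq aU^6$, so all degrees are at most $D$. The two members of a $K$-pair lie in equal or adjacent cells.

The operator $A=\pi_x(f)$ is self-adjoint. Its square $P$ has the symmetric nonnegative kernel $P(\gamma,\eta)=\int f(\gamma^{-1}\zeta)f(\zeta^{-1}\eta)\,d\zeta$. Restricting this integral to $aU$ gives
\begin{equation}\label{eq-P}
P(\gamma,\eta)\ge1/v_0\,,\qquad\gamma\in Q_a\,,\;\eta\in Q_b\,,\quad a=b\ \text{ or }\ a\sim b\,.
\end{equation}

(iii) {\em An operator with prescribed ground state.} Let $\rho$ be a tempered weight on $N$. The function $u=\sum_a\rho(a)^{1/2}1_{Q_a}$ is bounded, nonzero and square integrable, and $Pu\ge u$ by \eqref{eq-P}. Let $w=u/Pu$ where $u>0$, and $w=0$ elsewhere. Then $(x,w)\in\BG$ and $wPu=u$. The positive operator $T=AwA$ fixes the nonzero vector $Au$, so $\|T\|\ge1$. By \eqref{eq-FwF} and localization, there is $\psi$, vanishing off some $\alpha L_0$, with $\|\psi\|\le1$ and $\|T\psi\|\ge1-\theta$.

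Write $wA\psi=u\chi$, with $\chi=0$ where $u=0$. Then $\chi$ vanishes off $\alpha L_0\supp f$, and $u\chi\ne0$ because $A(u\chi)=T\psi$. Put
$$I=\langle\psi,T\psi\rangle=\int u\,(Pu)\,|\chi|^2\,d\gamma\,,\qquad J=\|T\psi\|^2=\langle u\chi,P(u\chi)\rangle\,.$$
Since $I\le\|T\psi\|$, one has $J\ge(1-\theta)I$, whence $I-J\le2\theta J$. Also $J\le\|f\|_I^2\|u\chi\|^2$. Expanding the square and using the symmetry of $P$ gives
\begin{equation}\label{eq-energy}
\iint P(\gamma,\eta)\,u(\gamma)u(\eta)\,|\chi(\gamma)-\chi(\eta)|^2\,d\gamma\,d\eta=2(I-J)\le4\theta\,\|f\|_I^2\,\|u\chi\|^2\,.
\end{equation}

(iv) {\em Back to the graph.} Let $\phi(a)=\big(\mu^x(Q_a)^{-1}\int_{Q_a}|\chi|^2\big)^{1/2}$. This function is supported in $N\cap\alpha L_1$, and
$$0<\|u\chi\|^2\le v_1\sum_a\rho(a)\phi(a)^2\,.$$
The triangle inequality in $L^2(Q_a\times Q_b)$ gives
$$\iint_{Q_a\times Q_b}|\chi(\gamma)-\chi(\eta)|^2\,d\gamma\,d\eta\ge v_0^2\,|\phi(a)-\phi(b)|^2\,.$$
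Moreover $\sqrt{\rho(a)\rho(b)}\ge\rho(a)/(2\sqrt D)$ for $a\sim b$. By \eqref{eq-P}, the left-hand side of \eqref{eq-energy} is therefore at least $\frac{v_0}{2\sqrt D}\sum_a\rho(a)|\nabla\phi|^2(a)$. With \eqref{eq-theta}, this proves \eqref{eq-folner}.

So Lemma~\ref{lem-graph} applies to the family of $L_1$-small subsets of $N$. Given a compact $C\subseteq\Omega$, let $F$ be the finite set of $a$ such that $Q_a$ meets $C$. The functions of the lemma, viewed as constant on each cell, form a $(K,\eps,L_1U^2)$-partition of $C$.
\end{proof}

\section{Proof of Theorem~\ref{th-main}}

\noindent It remains to compare uniform property~A with amenability at infinity. The partitions of Definition~\ref{def-A} live on compact pieces of single fibers. They are first glued into a continuous kernel on $\Gamma\times_r\Gamma$. The amenable extension is then obtained as the hull of a sequence of such kernels.

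\subsection{Continuous Kernels}

Let $k\ge0$ be a bounded continuous function on $\Gamma\times_r\Gamma$, and write $k_\gamma=k(\gamma,\cdot)$. It has {\em propagation} $L$ if $k(\gamma,\eta)=0$ unless $\gamma^{-1}\eta\in L$. It is a {\em $(K,\eps)$-kernel on $C\subseteq\Gamma$} if
\begin{equation}\label{eq-kernel}
\big|\,\|k_\gamma\|_1-1\big|\le\eps\,,\qquad\|k_\gamma-k_{\gamma'}\|_1\le\eps\,,
\end{equation}
for all $K$-pairs $(\gamma,\gamma')$ in $C$.

A {\em bump} for a compact set $E\subseteq\Gamma$ is a function $\beta\ge0$ in $C_c(\Gamma)$ with $\mu^y(\beta)\le1$ for all $y$, and with equality for $y\in r(E)\cup s(E)$. To get one, take $\beta_0\ge0$ in $C_c(\Gamma)$ which is positive at these units, and divide it by $\max\{c,\mu^{r(\cdot)}(\beta_0)\}$ with $c>0$ small.

\begin{lemma}\label{lem-kernel}
Let $\Gamma$ have uniform property A. For each admissible $K$ and each $0<\eps\le1$ there is a $(K,7\eps)$-kernel on all of $\Gamma$ with compact propagation.
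\end{lemma}

\begin{proof}
Let $\beta$ be a bump for $K$, with support $U$, and let $K'\supseteq U^{-1}KU$ be admissible. Let $L_0$ be given by Definition~\ref{def-A} for $(K',\eps)$. Let $\beta'$ be a bump for $L_0$, with support $U'$ and maximum $B$. Finally let $h\in C_c(\Gamma,[0,1])$ equal $1$ on $UL_0^{-1}U'$, and put $L=\supp h$.

(i) {\em One fiber.} Let $C\subseteq\Gamma$ be compact and let $x\in X$. The compact set $(C\cap\Gamma^x\cap s^{-1}(K))\,U$ has its sources in $K'$. Let $(\phi_i)$ be a $(K',\eps,L_0)$-partition of it, where $\phi_i\neq0$ vanishes off $\alpha_iL_0$. Then $s(\alpha_i)\in r(L_0)$, so $\beta'(\alpha_i^{-1}\cdot)$ is a probability density. On $\Gamma^x\times\Gamma^x$ put
$$k(\gamma,\eta)=\sum_i\Big(\int\beta(\gamma^{-1}\zeta)\,\phi_i(\zeta)^2\,d\zeta\Big)\,\beta'(\alpha_i^{-1}\eta)\,.$$
This function is continuous and bounded by $B$, and it vanishes unless $\gamma^{-1}\eta\in UL_0^{-1}U'$. For a $K$-pair $(\gamma,\gamma')$ in $C\cap\Gamma^x$ one has $\|k_\gamma\|_1=1$ and
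$$\|k_\gamma-k_{\gamma'}\|_1\le\iint\beta(\gamma^{-1}\zeta)\,\beta(\gamma'^{-1}\zeta')\sum_i\big|\phi_i(\zeta)^2-\phi_i(\zeta')^2\big|\,d\zeta\,d\zeta'\le2\eps\,,$$
because only $K'$-pairs $(\zeta,\zeta')$ contribute.

(ii) {\em One compact set.} Extend $k$ continuously to $\Gamma\times_r\Gamma$ with values in $[0,B]$, and multiply it by $h(\gamma^{-1}\eta)$. The values over $x$ are unchanged, and the propagation is now $L$. By (C), the two quantities in \eqref{eq-kernel} are continuous in $(\gamma,\gamma')$. The $K$-pairs in $C$ at which one of them is at least $3\eps$ form a compact set whose range misses $x$. So $k$ is a $(K,3\eps)$-kernel on $C\cap r^{-1}(O_x)$, for some open $O_x\ni x$.

The conditions \eqref{eq-kernel} are convex and involve one fiber at a time. Combining these kernels by a finite partition of unity over $r(C)$, subordinate to the $O_x$, gives a $(K,3\eps)$-kernel $k^C$ on $C$. Its bound $B$ and its propagation $L$ do not depend on $C$.

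(iii) {\em A slowly varying partition of $\Gamma$.} Exhaust $\Gamma$ by compact sets $E_j$, $j\ge0$, such that $E_j\cup E_jK$ lies in the interior of $E_{j+1}$. Let $l_j:\Gamma\to[0,1]$ be continuous, equal to $0$ on $E_j$ and to $1$ off $E_{j+1}$, and put $l=\sum_jl_j$. If $j$ is the first index with $\gamma\in E_j$, then $j-1\le l(\gamma)\le j$. Hence $l$ is continuous and proper, and it varies by at most $2$ on $K$-pairs. The functions
$$\chi_n=\max\{0,\,1-|\eps l/4-n|\}\,,\qquad n\ge0\,,$$
have compact supports and form a locally finite partition of unity. They satisfy $\sum_n|\chi_n(\gamma)-\chi_n(\gamma')|\le\eps$ on $K$-pairs.

(iv) {\em Gluing.} Let $C_n=\supp\chi_n\cup(\supp\chi_n)K$ and $k(\gamma,\eta)=\sum_n\chi_n(\gamma)\,k^{C_n}(\gamma,\eta)$. This function is continuous and bounded by $B$, with propagation $L$. For a $K$-pair,
$$k_\gamma-k_{\gamma'}=\sum_n\chi_n(\gamma)\big(k^{C_n}_\gamma-k^{C_n}_{\gamma'}\big)+\sum_n\big(\chi_n(\gamma)-\chi_n(\gamma')\big)\,k^{C_n}_{\gamma'}\,.$$
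In each nonzero term both $\gamma$ and $\gamma'$ belong to $C_n$. Hence $\|k_\gamma-k_{\gamma'}\|_1\le3\eps+\eps(1+3\eps)\le7\eps$. The first condition in \eqref{eq-kernel} holds by convexity.
\end{proof}

\subsection{Amenability at Infinity}

\begin{proposi}\label{prop-strong}
A groupoid with uniform property A is strongly amenable at infinity.
\end{proposi}

\begin{proof}
(i) Let $(K_n)_{n\ge1}$ be increasing admissible sets whose interiors cover $\Gamma$. Let $\beta_n$ be a bump for $K_n$, with support $U_n$, and let $K_n'\supseteq U_n^{-1}K_nU_n$ be admissible. Lemma~\ref{lem-kernel} gives a $(K_n',1/n)$-kernel $k_n$ on $\Gamma$, with a bound $B_n>0$ and compact propagation $L_n$. Let $\beta_n'$ be a bump for $L_n$, with support $U_n'$.

Let $W$ be the space of all $(x,(w_n)_n)$ with $(x,w_n)\in\BG_2$ for every $n$. It is an extension of $\Gamma$, by Lemma~\ref{lem-B} and Tychonov's theorem. The map
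$$x\longmapsto\big(x,(B_n^{-1}k_n|_{\Gamma^x\times\Gamma^x})_n\big)$$
is a continuous section of $W$. Let $Z_0$ be the union of the orbits of its values, and let $Z$ be the closure of $Z_0$. Then $Z$ is an extension with a continuous section.

(ii) For $z=(x,(w_n)_n)\in Z$ and $\eta\in\Gamma^x$ put
$$g_n(z,\eta)=B_n\iint\beta_n(\zeta)\,w_n(\zeta,\zeta')\,\beta_n'(\zeta'^{-1}\eta)\,d\zeta\,d\zeta'\,.$$
By (C), $g_n$ is continuous on $Z\rtimes\Gamma$. Assume first that $z\in Z_0$. Then $k=B_nw_n$ is a left translate of the restriction of $k_n$ to a fiber. So it has propagation $L_n$ and satisfies \eqref{eq-kernel} on $\Gamma^x$ for $(K_n',1/n)$. In particular $g_n(z,\eta)=0$ unless $\eta\in U_nL_nU_n'$. For $\gamma\in K_n\cap\Gamma^x$,
$$g_n(\gamma^{-1}z,\gamma^{-1}\eta)=\iint\beta_n(\gamma^{-1}\zeta)\,k(\zeta,\zeta')\,\beta_n'(\zeta'^{-1}\eta)\,d\zeta\,d\zeta'\,.$$
Here $\beta_n'(\zeta'^{-1}\cdot)$ is a probability density whenever $k(\zeta,\zeta')\ne0$. The functions $\beta_n$ and $\beta_n(\gamma^{-1}\cdot)$ are probability densities on $\Gamma^x$, and any two points of their respective supports form a $K_n'$-pair. Averaging \eqref{eq-kernel} over these pairs gives
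\begin{equation}\label{eq-reiter}
\Big|\int g_n(z,\eta)\,d\eta-1\Big|\le\frac1n\,,\qquad\int\big|g_n(\gamma^{-1}z,\gamma^{-1}\eta)-g_n(z,\eta)\big|\,d\eta\le\frac1n\,.
\end{equation}

(iii) The range map of $Z\rtimes\Gamma$ is open, so the arrows with range in $Z_0$ are dense. Hence the support condition holds for all $z\in Z$, and $g_n\in C_c(Z\rtimes\Gamma)$. By density and (C), \eqref{eq-reiter} holds for all $(z,\gamma)$ with $\gamma$ in the interior of $K_n$. After division by $\max\{1,\int g_n(z,\eta)\,d\eta\}$, the $g_n$ show that $Z\rtimes\Gamma$ is amenable.
\end{proof}

\begin{proposi}\label{prop-back}
A groupoid which is amenable at infinity has uniform property A.
\end{proposi}

\begin{proof}
Let $Z\rtimes\Gamma$ be amenable, let $K$ be admissible and let $\eps>0$. The arrows $(z,\gamma)$ with $\gamma\in K$ form a compact set. Divide the functions $g_n$ in the definition of amenability by $\max\{1/2,\int g_n(z,\eta)\,d\eta\}$. For $n$ large, this gives $g\ge0$ in $C_c(Z\rtimes\Gamma)$ such that, on that compact set,
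$$\int g(z,\eta)\,d\eta=1\,,\qquad\int\big|g(\gamma^{-1}z,\gamma^{-1}\eta)-g(z,\eta)\big|\,d\eta\le\eps^2\,.$$
Let $L_0$ be the projection of $\supp g$ to $\Gamma$, and let $U$ be a compact neighborhood of $s(L_0)$ in $\Gamma$.

Let $C\subseteq\Gamma^x$ be compact with $s(C)\subseteq K$, and choose any $z$ with $p(z)=x$. For $\gamma\in C$, the function $m_\gamma=g(\gamma^{-1}z,\gamma^{-1}\cdot)$ is a probability density supported in $\gamma L_0$. On $K$-pairs, $\|m_\gamma-m_{\gamma'}\|_1\le\eps^2$. Each $\alpha\in CL_0$ has the neighborhood $\alpha U$ in $\Gamma^x$. So $CL_0$ splits into finitely many Borel sets $Q_i\subseteq\alpha_iU$. The function $\phi_i(\gamma)=(\int_{Q_i}m_\gamma)^{1/2}$ vanishes off $\alpha_iUL_0^{-1}$. Since $|a-b|^2\le|a^2-b^2|$ for $a,b\ge0$, the $\phi_i$ form a $(K,\eps,UL_0^{-1})$-partition of $C$.
\end{proof}

\subsection{End of the Proof}

The implications (i)$\Rightarrow$(ii) and (iv)$\Rightarrow$(v) are trivial. Propositions~\ref{prop-conv}, \ref{prop-strong}, \ref{prop-back} and \ref{prop-IMS} give, in this order, (ii)$\Rightarrow$(iii), (iii)$\Rightarrow$(iv), (v)$\Rightarrow$(iii) and (iii)$\Rightarrow$(i). So (i)--(v) are equivalent.

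Next, (v)$\Rightarrow$(vi) is (E1). For (vi)$\Rightarrow$(vii), apply exactness and (E2) to the equivariant sequence
$$0\to C_0(\BG\setminus M)\to C_0(\BG)\to C_0(M)\to0\,,$$
where $M\subseteq\BG$ is closed and invariant. Finally, (vii)$\Rightarrow$(ii) is Lemma~\ref{lem-inner}. \qed

\section{Subshifts: Proof of Theorems~\ref{th-dyn}(b) and \ref{th-rate}}

\noindent The notation is that of Section~\ref{ssect-rate}. The gradient refers to the Cayley graph $g\sim gs$, and $\Lambda=4D$. Both lower bounds come from one weight.

\subsection{An Extremal Weight}

\begin{lemma}\label{lem-weight}
Let $\kappa=\eps_G(n)/(10\sqrt D)$. There is $j:G\to\ZM$, with $|j(g)-j(gs)|\le1$ for $s\in S$, such that $u=\Lambda^{j/2}$ belongs to $\ell^2(G)$ and
$$\sum_gu(g)^2\,|\nabla\phi|^2(g)\ge\kappa^2\,\|u\phi\|^2$$
for every complex function $\phi$ supported in a ball of radius $n$.
\end{lemma}

\begin{proof}
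Let $\delta=\eps_G(n)/5$, so that $0<\delta\le1/3$. Suppose that the hypothesis of Lemma~\ref{lem-graph} holds for the family of balls of radius $n$. Index the resulting functions by the centers of their balls, and let $F$ increase to $G$. At a point $g$ only the indices in $B(g,n)$ contribute. So a diagonal argument gives $\eps_G(n)\le4\delta$, which is false.

Hence some tempered $\rho$ satisfies $\sum\rho|\nabla\phi|^2\ge\delta^2\sum\rho|\phi|^2$ for all real, and thus all complex, $\phi$ supported in a ball of radius $n$. As the Cayley graph is connected, $\rho>0$. Put $j=\lfloor\log_\Lambda\rho\rfloor$. Then $u^2\le\rho\le\Lambda u^2$, and the claim follows since $\kappa^2=\delta^2/\Lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-dyn}(b)}

If $\eps_G(n)\to0$, then $G$ has uniform property~A, and it is exact by Theorem~\ref{th-main}. So here the constants of Lemma~\ref{lem-weight} are bounded below by some $\kappa_0>0$. Let $u_n$ be the corresponding functions, and put
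$$V_n(g)=\sum_{s\in S}\frac{u_n(gs)}{u_n(g)}\,.$$
All the $V_n$ take values in the finite set $\Vv$ of sums of $D$ terms from $\{\Lambda^{-1/2},1,\Lambda^{1/2}\}$. Let $Y_n\subseteq\Vv^G$ be the orbit closure of $V_n$. Since $H_{V_n}u_n=0$, one has $0\in\spec(H_{Y_n})$. On the other hand, if $\psi=u_n\phi$ is supported in a ball of radius $n$, then
$$\langle\psi,H_{V_n}\psi\rangle=\frac12\sum_{g,s}u_n(g)\,u_n(gs)\,|\phi(g)-\phi(gs)|^2\ge c\,\|\psi\|^2\,,\qquad c=\frac{\kappa_0^2}{2\sqrt\Lambda}\,.$$
A subsequence of $(Y_n)$ converges to a subshift $Y$. Each finite pattern of any $V\in Y$ occurs in $V_n$ for infinitely many $n$. Hence $\langle\psi,H_V\psi\rangle\ge c\|\psi\|^2$ for all finitely supported $\psi$, and $\inf\spec(H_Y)\ge c>0$. \qed

\subsection{Proof of Theorem~\ref{th-rate}}

(a) Let $\eps>\eps_G(n)$, and let $(\phi_c)_{c\in G}$ be a corresponding family, with $\phi_c$ supported in $B(c,n)$. Then $\sum_c|\phi_c(gh)-\phi_c(g)|^2\le|h|^2\eps^2$. By Minkowski's inequality,
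$$\Big(\sum_c\|[H_z,\phi_c]\psi\|^2\Big)^{1/2}\le|H|\,\eps\,\|\psi\|\,.$$
Let $z\in Y$, $\lambda\in\spec(H_z)$ and $\theta>0$. Choose a finitely supported unit vector $\psi$ with $\|(H_z-\lambda)\psi\|\le\theta$. Then
$$\sum_c\|(H_z-\lambda)\phi_c\psi\|^2\le(\theta+|H|\eps)^2\sum_c\|\phi_c\psi\|^2\,,$$
so the same inequality holds for a single $c$ with $\phi_c\psi\ne0$. The vector $H_z\phi_c\psi$ depends on $z$ only through its restriction to $B(c,n+2R)$, and some $z'\in Y'$ has the same restriction. Hence $\dist(\lambda,\spec(H_{z'}))\le\theta+|H|\eps$. It remains to let $\theta\to0$ and $\eps\to\eps_G(n)$, and to exchange $Y$ and $Y'$.

(b) Let $\kappa,j,u$ be given by Lemma~\ref{lem-weight}, and let $\Aa=\ZM/3\ZM\times\{0,1\}$. A configuration is a pair $z=(a,\chi)$ of functions on $G$. Let $i(g,s)\in\{-1,0,1\}$ represent $a(g)-a(gs)$. Define $d:\ell^2(G)\to\ell^2(G,\CM^S)$, and $H_z$ on the direct sum of these two spaces, by
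$$(d\psi)(g)_s=\psi(g)-\Lambda^{i(g,s)/2}\,\psi(gs)\,,\qquad H_z=\begin{pmatrix}\kappa(2\chi-1)&\chi d^\ast\\ d\chi&-\kappa\end{pmatrix}.$$
This Hamiltonian has range $1$. For $s\in S$, the matrix $t_s$ has at most two nonzero entries. They lie in different rows and columns and have modulus at most $\sqrt\Lambda$. So $0<|H|\le2D^{3/2}$.

From now on let $a$ be the reduction of $j$ modulo $3$. Then
$$(d(u\phi))(g)_s=u(g)\big(\phi(g)-\phi(gs)\big)\,.$$
Hence $du=0$, while $\|d\psi\|\ge\kappa\|\psi\|$ for $\psi$ supported in a ball of radius $n$. Let $\bar z=(a,1)$ and $z_c=(a,1_{B(c,n)})$. Let $Y'$ be the subshift generated by all the $z_c$, and let $Y$ be generated by $Y'$ and $\bar z$. These subshifts are $n$-close. The vector $(u,0)$ shows that $\kappa\in\spec(H_{\bar z})\subseteq\spec(H_Y)$.

The operator $H_{z_c}+\kappa$ has finite rank. So any $\lambda>0$ in the spectrum of $H_{z_c}$ has an eigenvector $(\psi,\xi)$. The eigenvalue equation gives
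$$\psi=\chi\psi\,,\qquad(\lambda+\kappa)\xi=d\psi\,,\qquad(\lambda-\kappa)\psi=\chi d^\ast\xi\,.$$
Thus $\psi\ne0$ and $(\lambda^2-\kappa^2)\|\psi\|^2=\|d\psi\|^2\ge\kappa^2\|\psi\|^2$. This means that $H_z(H_z-\sqrt2\kappa)\ge0$ for $z=z_c$. By covariance and strong continuity, the same holds for all $z\in Y'$. Therefore $\spec(H_{Y'})$ misses $(0,\sqrt2\kappa)$, and the Hausdorff distance is at least
$$(\sqrt2-1)\,\kappa\ge\frac{\eps_G(n)}{25\sqrt D}\ge\frac{|H|\,\eps_G(n)}{50D^2}\,,$$
as claimed. \qed

\subsection{Proof of Corollary~\ref{cor-holder}}

(i) The first assertion follows at once from the two parts of Theorem~\ref{th-rate}.

(ii) If $G$ has finite Assouad--Nagata dimension, there are integers $c,m$ with the following property. For each $k\ge1$, there is a cover of $G$ by sets $U_i$ of diameter at most $ck$, such that every ball of radius $k$ meets at most $m$ of them. Put $\Phi_i(g)=\max\{0,k-\dist(g,U_i)\}$. Then $|\Phi(g)|\ge k$ and $|\Phi(g)-\Phi(gs)|\le\sqrt{2m}$. The family $\Phi_i/|\Phi|$ gives $\eps_G((c+1)k)\le2\sqrt{2m}/k$. Polycyclic groups have finite Assouad--Nagata dimension \cite{HP}. So do hyperbolic groups, because they embed quasi-isometrically in finite products of trees \cite{BDS}.

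(iii) Assume that $\eps_G(n)=O(n^{-\tau})$. Let $\xi_k(g)=(\phi_c(g))_c\in\ell^2(G)$ come from a family for the radius $2^k$ with $\eps\le2\eps_G(2^k)$. Following a standard construction (see \cite{Te}), consider
$$g\longmapsto\bigoplus_k2^{k\tau/2}\big(\xi_k(g)-\xi_k(e)\big)\,.$$
This map is Lipschitz. It sends points more than $2^{k+1}$ apart to points at least $2^{k\tau/2}$ apart. So the Hilbert compression exponent of $G$ is at least $\tau/2$. Austin \cite{Au} constructed a finitely generated amenable group for which this exponent is $0$. \qed

\end{document}
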